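\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak m}
\newcommand{\fX}{\mathfrak X}
\newcommand{\tX}{\widetilde{\mathfrak X}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\OX}{\widehat{\mathcal O}_X}
\newcommand{\OXp}{\widehat{\mathcal O}_X^+}
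\newcommand{\OC}{\mathcal O\mathbb C}
\newcommand{\hL}{\widehat\Lambda}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\proet}{\mathrm{pro\acute et}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\HIG}{\mathrm{HIG}}
\newcommand{\rR}{\mathrm R}
\newcommand{\rH}{\mathrm H}
\newcommand{\za}{\langle}
\newcommand{\ya}{\rangle}

\begin{document}
\title{The optimal range of the small $p$-adic Simpson correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the $p$-adic Simpson correspondences on an arbitrary smooth rigid space which are local and compatible with tensor products and families: they are exactly those attached to integral Faltings' extensions. Every liftable formal model, however singular, provides such an extension. In the case of good reduction, the correspondence extends beyond Hitchin-small bundles if and only if some power of Frobenius lifts modulo $p^2$. An example of rank one shows that the constant $\frac2{p-1}$ cannot be improved in general by any construction preserving the spectrum of the Higgs field.
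\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Simpson's correspondence relates local systems on a compact K\"ahler manifold to Higgs bundles. Its $p$-adic counterpart compares Higgs bundles on a smooth rigid space $X$ with generalised representations, that is, with vector bundles on $X_{\proet}$. For small objects on schemes with toroidal singularities it is due to Faltings \cite{Fal} and Abbes--Gros--Tsuji \cite{AGT}. Following the approach of Liu--Zhu \cite{LZ}, Wang \cite[Theorem 1.1]{Wan} constructed it on the generic fibre of a liftable smooth formal scheme, by means of an integral Faltings' extension and an overconvergent period sheaf. For a lifting to $\mathrm A_{\inf}/\xi^2$, Wang's Higgs fields have to be divisible by $p^b$ for some $b>\frac2{p-1}$.

Ansch\"utz--Heuer--Le Bras \cite{AHLB1,AHLB2} showed that it suffices to impose this bound on the eigenvalues of the Higgs field, a condition called Hitchin-smallness. They also weakened the lifting assumption and treated perfectoid families. Sheng--Wang \cite{SW} extended their theorem to semi-stable reduction. Two further results dispense with smallness. Heuer's equivalence \cite{Heu2} applies to all bundles, but needs $X$ to be proper and is not local on $X$. The equivalence of Bhatt--Zhang (see \cite[\S4]{Bha}) applies to every $X$, but its Higgs bundles are twisted by a gerbe on the cotangent bundle.

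In this paper we determine on which spaces, and up to which bound, there is an untwisted correspondence that is local on $X$. Let $C$ be a complete algebraically closed extension of $\bQ_p$, let $\m\subset\cO_C$ be the maximal ideal, and put $\pi=\zeta_p-1$. Given an $\cO_X^+$-lattice $\Lambda\subset\Omega^1_X(-1)$, a Higgs field is \emph{$\Lambda$-bounded} if its eigenvalues lie in $\Lambda$, and \emph{$\Lambda$-small} if they lie in $\pi\m\Lambda$. The same words apply to a generalised representation through its geometric Sen field. An \emph{integral Faltings' extension with lattice $\Lambda$} is an extension of $\Lambda\otimes\OXp$ by $\OXp$ which induces the canonical isomorphism $\Omega^1_X(-1)\cong\rR^1\nu_*\OX$. A \emph{Simpson correspondence with bound $\Lambda$} is an exact tensor equivalence between the $\Lambda$-bounded objects on the two sides, given compatibly over all spaces smooth over $X$, which turns Higgs fields into Sen fields. See Definitions \ref{dfn-small}, \ref{dfn-Faltings} and \ref{dfn-Simpson}. Our main theorem is the following.

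\begin{thm}[Theorem \ref{thm-corr}, Proposition \ref{prop-model}, Theorem \ref{thm-class}]\label{main}
Let $X$ be any smooth rigid space over $C$, and let $\nu:X_{\proet}\to X_{\et}$ be the projection.
\begin{enumerate}
\item An integral Faltings' extension with lattice $\Lambda$ induces an exact tensor equivalence between $\Lambda$-small generalised representations $\cL$ and $\Lambda$-small Higgs bundles $(\cH,\theta)$. It satisfies $\rR\nu_*\cL\simeq\HIG(\cH,\theta)$ and commutes with pull-back along all morphisms compatible with the extensions.
\item Let $\fX$ be an arbitrary admissible formal model of $X$. A flat lifting of $\fX$ to $\mathrm A_{\inf}/\xi^2$ determines an integral Faltings' extension with lattice $\pi\cJ\Omega^+(-1)$. Here $\Omega^+$ is the torsion-free quotient of $\widehat\Omega^1_{\fX}\otimes\cO_X^+$, and $\cJ$ is the annihilator of its torsion.
\item Conversely, assume that $X$ is quasi-compact and quasi-separated. Then every Simpson correspondence with bound $\Lambda$ is the restriction of the equivalence attached to an integral Faltings' extension with lattice $\eta^{-1}\Lambda$, for some $0\ne\eta\in\pi\m$.
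\end{enumerate}
\end{thm}

The ideal $\cJ$ contains the Jacobian ideal of $\fX$. If $\fX$ is smooth, then $\cJ=\cO_X^+$, and (1) and (2) give back the Hitchin-small correspondence over $C$. The ramified liftings of \cite{Wan} are also allowed in Proposition \ref{prop-model}. Hence (2) has a version for every formal model defined over a discretely valued field with perfect residue field. Theorem \ref{thm-class} makes (3) into an equivalence of groupoids. One consequence is that the reduction type is irrelevant to the existence of a small correspondence.

\begin{cor}[Corollary \ref{cor-lift}]
A quasi-compact and quasi-separated smooth rigid space over $C$ has a Simpson correspondence with some bound if and only if it lifts to $\mathrm B_{\rm dR}^+/\xi^2$.
\end{cor}

The classification allows us to locate the best bound in the setting of \cite{Wan}. Let $\fX\neq\emptyset$ be quasi-compact and smooth of relative dimension $d\ge1$, with a lifting $\tX$ to $\mathrm A_{\inf}/\xi^2$. Let $c(\tX)$ be the supremum of the rational $c\geq0$ such that $p^c$ divides the class of the integral Faltings' extension. Let $\kappa$ be the residue field of $C$. Let $h\in\{1,2,\dots,\infty\}$ be the least $n\geq1$ such that the $n$-th power of the absolute Frobenius of the special fibre lifts to $\tX\otimes W_2(\kappa)$.

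\begin{thm}[Theorem \ref{thm-Frob}]\label{main-Frob}
For rational $a\le\frac2{p-1}$, the Hitchin-small correspondence attached to $\tX$ extends to a Simpson correspondence with bound $p^a\Omega^+(-1)$ if and only if $a>\frac2{p-1}-c(\tX)$. We have $c(\tX)>0$ if and only if $h<\infty$. If $\tX$ comes from a smooth formal scheme over $W(\kappa)$, then
\[
\frac1{p^h-1}\le c(\tX)\le\frac1{p^h-p^{h-1}}.
\]
\end{thm}

For example, the Hitchin-small locus is the exact range for every curve of genus at least two with good reduction. It is never the exact range for an abelian variety whose reduction has $p$-rank zero. Over $W(\kappa)$, a lifting of Frobenius modulo $p^2$ makes the exact range $a>\frac1{p-1}$. In \cite{AHLB1} that range is obtained from a splitting of the Hodge--Tate stack.

The negative assertions so far concern correspondences that are local and compatible with tensor products. The last theorem needs neither condition.

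\begin{thm}[Theorem \ref{thm-sharp}]\label{main-sharp}
For every $p$ there are a smooth formal scheme over $W(\kappa)$, with generic fibre $X$ over $C$, and a global integral $1$-form $\omega$ with the following property. For $\lambda\in C$, the form $\lambda\omega/t$ is the Sen field of a generalised representation of rank one on $X$ if and only if $\nu_p(\lambda)>\frac2{p-1}$.
\end{thm}

That some $1$-forms are not Sen fields of line bundles goes back to \cite{Heu1}. The optimality of Hitchin-smallness is asserted in \cite[\S1.4]{AHLB2}, with a pointer to elliptic curves with supersingular reduction. These have $h\le2$, so by Theorem \ref{main-Frob} they do not detect the constant $\frac2{p-1}$ itself.

Theorem \ref{main} (1) is proved by known methods. We combine Wang's period sheaf with the geometric Sen theory of Rodr\'iguez Camargo \cite{RC1}, and we twist by the exponential of a torsor of liftings, as in \cite{Fal,OV,AGT,Heu2,AGT2}. The main new ingredient for (3) is a Cartier duality statement for \emph{closed} polydiscs, Proposition \ref{prop-ext}. Cartier duality for the whole cotangent bundle, and its relation to the gerbe of Bhatt--Zhang, is the subject of \cite{RC2}. The lower bound in Theorem \ref{main-Frob} comes from an iteration with Witt vectors of length two. We do not have a closed formula for $c(\tX)$ when $1<h<\infty$, and we do not treat perfectoid families.

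\subsection{Notations}
We normalise the valuation by $\nu_p(p)=1$, and fix compatible systems $(p^a)_{a\in\bQ}$ and $\epsilon=(\zeta_{p^n})_n$. For $\alpha=m/p^n$ put $\zeta^\alpha=\zeta_{p^n}^m$. We use $t=\log[\epsilon]$ as a basis of $\bZ_p(1)$. Put $A_2=\mathrm A_{\inf}/\xi^2$. The kernel of $A_2\to\cO_C$ is generated by $t/\pi$. For $0\ne\rho\in\pi\cO_C$ put
\[
\xi_\rho=t/\rho,\qquad A_\rho=A_2+\xi_\rho\cO_C\subset\mathrm B_{\rm dR}^+/\xi^2 .
\]
Thus $A_\pi=A_2$, and the ring used in \cite{Wan} for a discretely valued field $k$ is $A_{\rho_k}$.

Rigid spaces are regarded as adic spaces, and $X$ is always smooth over $C$, of dimension $d$. We write $\bB^d$ for the closed unit polydisc. We use the site $X_{\proet}$ of \cite{Sch1}, and put $\bA_2=\bA_{\inf}/\xi^2$. Cohomology of quasi-compact and quasi-separated (qcqs) objects of this site commutes with filtered colimits. For a finite locally free $\cO_X^+$-module $\Lambda$, put $\hL=\Lambda\otimes_{\cO_X^+}\OXp$. A generalised representation is a finite locally free $\OX$-module. A Higgs field on a vector bundle or generalised representation $\cV$ is a linear map $\theta:\cV\to\cV\otimes\Omega^1_X(-1)$ with $\theta\wedge\theta=0$. We denote its complex by $\HIG(\cV,\theta)$, and its contraction with a tangent vector $v$ by $\theta(v)$.

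A map is \emph{standard \'etale} if it is a composite of rational embeddings and finite \'etale maps. A \emph{chart} is an affinoid $U=\Spa(R,R^\circ)$ in $X_{\et}$ with a standard \'etale map $(T_1,\dots,T_d)$ to the unit torus. Adjoining the $T_i^{1/p^n}$ gives covers $U_n$, and an affinoid perfectoid cover $U_\infty$ with ring
\begin{equation}\label{eq-decomp}
R_\infty=\widehat{\bigoplus}_{\alpha\in(\bZ[1/p]\cap[0,1))^d}R\,T^\alpha .
\end{equation}
Its Galois group is $\Gamma=\bigoplus_i\bZ_p\gamma_i$, where $\gamma_iT^\alpha=\zeta^{\alpha_i}T^\alpha$. We put $\partial_i=tT_i\frac{\partial}{\partial T_i}$. A \emph{refinement} of $U$ is a chart which is standard \'etale over some $U_n$, with coordinates $T_i^{1/p^n}$. Passing to it replaces $\gamma_i$ and $\partial_i$ by $\gamma_i^{p^n}$ and $p^n\partial_i$. Every \'etale covering of $U$ is dominated by a covering by refinements.

\subsection{Organization}
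Section \ref{sec-ext} introduces integral Faltings' extensions with a general lattice, constructs them from formal models, and studies their period sheaves. The associated correspondence is established in Section \ref{sec-corr}, and the classification in Section \ref{sec-class}. Theorems \ref{main-Frob} and \ref{main-sharp} are proved in Section \ref{sec-opt}. The appendix treats multiplicative line bundles on polydiscs, and is independent of the other sections.

\section{Faltings torsors and their period sheaves}\label{sec-ext}

\subsection{Sen fields and smallness}
We use the following known results. Part (1) is in \cite[Lemma 5.5, Corollary 6.19]{Sch1} and \cite[Proposition 3.23, Lemma 3.24]{Sch2}. Parts (2) and (3) are the main theorem of \cite{RC1} and its local description; see also \cite[\S4]{Heu2}. Our sign convention is that of \cite{Wan}.

\begin{thm}\label{thm-Sen}
\begin{enumerate}
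\item We have $\nu_*\OX=\cO_X$ and $\nu_*\OXp=\cO_X^+$. There is an isomorphism $\rR^1\nu_*\OX\cong\Omega^1_X(-1)$, functorial in $X$. On a chart, $\rH^1(U,\OX)=\Hom_{\rm cts}(\Gamma,R)$, and $f$ corresponds to $\sum_if(\gamma_i)\dlog T_i/t$.
\item Every generalised representation $\cL$ has a Higgs field $\theta_{\cL}$, its \emph{Sen field}, which is natural in $\cL$ and compatible with tensor products and pull-backs. It vanishes if and only if $\cL=\nu^*\cH$ for a vector bundle $\cH$ on $X_{\et}$.
\item The space $X$ is covered by charts on which $\cL(U_\infty)=M\otimes_RR_\infty$ for a $\Gamma$-stable finite free $R$-submodule $M$. For any such $M$, the operator $\theta_{\cL}(\partial_i)$ acts on $M$ as $-\log\gamma_i=-\lim_np^{-n}(\gamma_i^{p^n}-1)$.
\end{enumerate}
\end{thm}

By base change, the existence of $M$ in (3) passes to refinements.

\begin{dfn}\label{dfn-small}
A \emph{partial lattice} is an $\cO_X^+$-submodule $\Lambda\subset\Omega^1_X(-1)$, finite free locally in the analytic topology, such that $\Lambda[\frac1p]$ is a subbundle. It is a \emph{lattice} if $\Lambda[\frac1p]=\Omega^1_X(-1)$.

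A Higgs field $\theta$ is \emph{$\Lambda$-bounded} if it has values in $\Lambda[\frac1p]$ and, for each local section $v$ of $\Lambda^\vee$, the characteristic polynomial of $\theta(v)$ has coefficients in $\cO_X^+$. It is \emph{$\Lambda$-small} if it is locally $\eta\Lambda$-bounded for some $0\neq\eta\in\pi\m$. A generalised representation is $\Lambda$-bounded or $\Lambda$-small if its Sen field is.
\end{dfn}

The operators $\theta(v)$ commute. Hence boundedness can be tested on a basis of $\Lambda^\vee$, and is preserved by tensor products and duals. If $\theta$ is $\Lambda$-bounded, the $\theta(v)$ generate a finite $\cO_X^+$-algebra by the Cayley--Hamilton theorem. So $\exp\theta(v)$ converges for $v\in\pi\m\hL^\vee$. If $\theta$ is $\Lambda$-small, it converges for all $v\in\hL^\vee$. Partial lattices will only occur as pull-backs of lattices along smooth morphisms.

\subsection{Faltings torsors}
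Let $\Lambda$ be a partial lattice, and put $V=\Lambda^\vee[\frac1p]$. A torsor under $\nu^*V$ has a class in
\[
\rH^0(X,\rR^1\nu_*\nu^*V)=\Hom(\Lambda[\tfrac1p],\Omega^1_X(-1)).
\]

\begin{dfn}\label{dfn-Faltings}
A torsor on $X_{\proet}$ under a subgroup of $\nu^*V$ is a \emph{Faltings torsor} if the class of the induced $\nu^*V$-torsor is the inclusion. An \emph{integral Faltings' extension with lattice $\Lambda$} is an extension of $\OXp$-modules
\[
0\to\OXp\to\cE^+\to\hL\to0
\]
whose $\hL^\vee$-torsor $\cP$ of sections $\sigma:\hL\to\cE^+$ is a Faltings torsor.
\end{dfn}

Giving $\cE^+$ is the same as giving $\cP$. By Theorem \ref{thm-Sen} (1), the pull-back of a Faltings torsor along a smooth morphism $f$ is a Faltings torsor for $f^*\Lambda$.

We call a chart $U$ \emph{adapted} to $\cP$ if $\Lambda$ is free on $U$, the images of the $\partial_i$ in $V(U)$ lie in $p^2\Lambda^\vee(U)$, and there is $\sigma\in\cP(U_\infty)$ with
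\begin{equation}\label{eq-adapted}
\gamma_i\sigma=\sigma+\partial_i\qquad(1\le i\le d).
\end{equation}
A refinement of an adapted chart is adapted.

\begin{lem}\label{lem-adapted}
Let $\cP$ be a Faltings torsor under $\hL^\vee$. Every chart $U$ is covered by refinements adapted to $\cP$.
\end{lem}
\begin{proof}
We may assume that $\Lambda$ is free on $U$. Let $\cQ$ be the induced $\nu^*V$-torsor. It is trivial on $U_\infty$, and its class in $\rH^1(U,\nu^*V)$ is $\gamma_i\mapsto\partial_i$. So some $\sigma\in\cQ(U_\infty)$ satisfies \eqref{eq-adapted}. Choose $n$ with $p^n\partial_i\in p^2\Lambda^\vee(U)$ for all $i$. Then the image of $\sigma$ in $\cQ/\hL^\vee$ descends to $U_n$. The subtorsor $\cP$ identifies $\cQ/\hL^\vee$ with
\[
\nu^*V/\hL^\vee=\nu^{-1}(V/\Lambda^\vee).
\]
So this image is a section of the \'etale sheaf $V/\Lambda^\vee$ over $U_n$. It lifts to some $v\in V(U')$ on each member $U'$ of an \'etale covering of $U_n$. The section $\sigma-v$ lies in $\cP(U'_\infty)$ and satisfies \eqref{eq-adapted} for the refinement $U'$.
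\end{proof}

\subsection{The extension attached to a formal model}
Let $\fX$ be an admissible formal $\cO_C$-scheme with smooth generic fibre $X$. Let $\Omega^+$ be the image of $\widehat\Omega^1_{\fX}\otimes_{\cO_{\fX}}\cO_X^+\to\Omega_X^1$, and let $\cJ\subset\cO_X^+$ be the annihilator of the kernel.

Locally write $\fX=\Spf(A)$ with $A=\cO_C\za x_1,\dots,x_m\ya/I$. Then $\widehat\Omega^1_{\fX}\otimes\cO_X^+=(\cO_X^+)^m/N$, where $N$ is generated by $dI$. The Jacobian matrix has rank $m-d$ at every point of $X$. If $m>d$, we cover $X$ by rational subsets on which one entry divides all the others in $\cO_X^+$. That entry is a unit in $\cO_X$. We clear its row and column and repeat. Locally on $X$ this gives a basis $\varepsilon_1,\dots,\varepsilon_m$ of $(\cO_X^+)^m$ with
\begin{equation}\label{eq-Smith}
N=\bigoplus_{i\le m-d}\cO_X^+e_i\varepsilon_i,\qquad e_i\in\cO_X^+\cap\cO_X^\times,\qquad e_1\mid e_2\mid\dots\mid e_{m-d}.
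\end{equation}
Therefore $\Omega^+(-1)$ is a lattice. The ideal $\cJ$ is generated by $e_{m-d}$ (by $1$ if $m=d$), so it is invertible and contains the Jacobian ideal $(\prod e_i)$.

\begin{prop}\label{prop-model}
Let $\tX$ be a flat lifting of $\fX$ to $A_\rho$. Let $\cP$ be the sheaf of $A_\rho$-algebra homomorphisms
\[
\cO_{\tX}\to\bA_2+\xi_\rho\cJ^{-1}\OXp\subset\bA_2[\tfrac1p]
\]
which lift $\cO_{\fX}\to\OXp$. Then $\cP$ is a Faltings torsor under $\hL^\vee$, where $\Lambda=\rho\cJ\Omega^+(-1)$.
\end{prop}
\begin{proof}
Two lifts differ by a derivation $\cO_{\fX}\to\xi_\rho\cJ^{-1}\OXp$. The target is $p$-complete and torsion-free, so these derivations form the sheaf $\hL^\vee$.

We show that lifts exist locally. Write $\tX=\Spf(A_\rho\za x\ya/\widetilde I)$. By flatness, $\widetilde I/\xi_\rho\widetilde I=I$. Let $\Spa(S,S^+)\in X_{\proet}$ be affinoid perfectoid, lying over an open on which \eqref{eq-Smith} holds. Lifting the images of the $x_i$ gives
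\[
\varphi:A_\rho\za x\ya\to\mathrm A_{\inf}(S^+)/\xi^2+\xi_\rho S^+ .
\]
The restriction of $\varphi$ to $\widetilde I$ has the form $\xi_\rho b$ for an $A$-linear map $b:I/I^2\to S^+$. Since $X$ is smooth, $d:(I/I^2)[\frac1p]\to A[\frac1p]^m$ is split injective. So $b=u\circ d$ for a linear form $u$ on $S^m$. As $u(N)\subset S^+$, we have $u(\varepsilon_i)\in e_i^{-1}S^+$ for $i\le m-d$. We may set $u(\varepsilon_i)=0$ for $i>m-d$. Then $u$ maps $(S^+)^m$ into $\cJ^{-1}S^+$. The homomorphism $\varphi-\xi_\rho\,u\circ d$ kills $\widetilde I$ and is a section of $\cP$.

It remains to compute the class of the induced torsor $\cQ$ under $\hL^\vee[\frac1p]$. Locally on $X$ we may assume that $dx_1,\dots,dx_d$ is a basis of $\Omega_X^1$, and that the functions $T_i=1+px_i$ form a chart. Evaluation at the elements $1+px_i$ of $\cO_{\tX}$ is a map of torsors, hence an isomorphism, from $\cQ$ to the sheaf of lifts of $(T_1,\dots,T_d)$ to $\bA_2[\frac1p]$. The Teichm\"uller lifts $[T_i^\flat]$ thus define $\sigma\in\cQ(U_\infty)$. Since $\gamma_i[T_j^\flat]=[T_j^\flat]+\delta_{ij}tT_j$, this section satisfies \eqref{eq-adapted}.
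\end{proof}

\begin{rmk}
For smooth $\fX$, this is the Higgs--Tate torsor of \cite{AGT}. Its class is compared with that of Wang's extension in \cite[\S2.2]{Wan}. For $\rho=\pi$, being $\Lambda$-small is then the same as being Hitchin-small. For semi-stable $\fX$ with a \emph{logarithmic} lifting, \cite{SW} constructs an extension with a larger lattice. The results of the next two sections apply to it as well.
\end{rmk}

\subsection{Period sheaves}
Let $\cE^+$ be an integral Faltings' extension with lattice $\Lambda$. We follow the construction of \cite[\S2.3]{Wan}. For $0\neq r\in\m$, let $\cE_r^+\subset\cE^+$ be the preimage of $r\hL$, and put
\[
\OC^\dagger=\varinjlim_{r}\Big(\varinjlim_n\operatorname{Sym}^n\cE_r^+\Big)^{\wedge}_p[\tfrac1p].
\]
The projection $\cE^+\to\hL$ extends to an $\OX$-linear derivation $\Theta:\OC^\dagger\to\OC^\dagger\otimes\Omega^1_X(-1)$. Given a basis $\lambda_1,\dots,\lambda_d$ of $\Lambda$ and a section $\sigma$ of $\cP$, put $Y_j=\sigma(\lambda_j)$. Then $\Theta=\sum_j\frac{\partial}{\partial Y_j}\otimes\lambda_j$.

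\begin{prop}\label{prop-period}
The complex $\HIG(\OC^\dagger,\Theta)$ is a resolution of $\OX$, and $\rR\nu_*\OC^\dagger=\cO_X$.
\end{prop}
\begin{proof}
Let $\Spa(S,S^+)$ be an affinoid perfectoid object over which the $\lambda_j$ and $\sigma$ exist. Over it, $\varinjlim_n\operatorname{Sym}^n\cE_r^+=\OXp[rY]$ is a free $\OXp$-module. By \cite[Lemmas 4.10 and 3.18]{Sch1}, the sheaf $\OC^\dagger$ has no higher cohomology there, and its ring of sections is $\varinjlim_rS\za rY\ya$. Integration in $Y_j$ maps $S\za rY\ya$ to $S\za r'Y\ya$ whenever $|r|<|r'|<1$. So the de Rham complex of this ring over $S$ is a resolution of $S$. This proves the first assertion.

By Lemma \ref{lem-adapted}, it remains to show that $\rR\Gamma(U,\OC^\dagger)=R$ for an adapted chart $U$. Apply the previous paragraph to the terms $U_\infty\times\Gamma^n$ of the \v Cech nerve of $U_\infty\to U$. We find that $\rR\Gamma(U,\OC^\dagger)$ is the colimit over $r$ of the continuous $\Gamma$-cohomology of
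\[
R_\infty\za rY\ya=\widehat{\bigoplus}_\alpha R\za rY\ya T^\alpha .
\]
This cohomology is computed by the Koszul complex of the $\gamma_i-1$. By \eqref{eq-adapted}, $\gamma_i$ acts on the summand of index $\alpha$ as $\zeta^{\alpha_i}\exp(D_i)$, where $D_i=\sum_j\za\partial_i,\lambda_j\ya\frac\partial{\partial Y_j}$ has norm at most $|p|^2$.

If $\alpha_i\ne0$, then $|\zeta^{\alpha_i}-1|\ge|\pi|>|p|^2$. So $\gamma_i-1$ is invertible on that summand, with inverse of norm at most $|\pi|^{-1}$. Grouping the indices by their first nonzero coordinate, we see that the completed sum over $\alpha\neq0$ has no cohomology.

On the summand $\alpha=0$, the operator $\gamma_i-1$ is the product of $D_i$ and the invertible operator $\sum_{k\ge1}D_i^{k-1}/k!$. The matrix $(\za\partial_i,\lambda_j\ya)$ is invertible over $R$. Hence the Koszul complex is isomorphic, compatibly in $r$, to the de Rham complex of $R\za rY\ya$ over $R$. In the colimit this is a resolution of $R$.
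\end{proof}

\section{The correspondence attached to an extension}\label{sec-corr}

\subsection{Statement and preliminaries}

\begin{thm}\label{thm-corr}
Let $\cE^+$ be an integral Faltings' extension on $X$ with lattice $\Lambda$.
\begin{enumerate}
\item Let $\cL$ be a $\Lambda$-small generalised representation. Then $\rR\nu_*(\cL\otimes\OC^\dagger)$ is a vector bundle $\cH(\cL)$ of the same rank, placed in degree $0$, on which $\Theta$ induces a $\Lambda$-small Higgs field.
\item Let $(\cH,\theta)$ be a $\Lambda$-small Higgs bundle. Then the kernel $\cL(\cH,\theta)$ of $\theta\otimes1+1\otimes\Theta$ on $\cH\otimes\OC^\dagger$ is a $\Lambda$-small generalised representation of the same rank. Its Sen field is induced by $\theta$.
\item These functors are mutually quasi-inverse exact tensor equivalences. For corresponding objects, $\cL\otimes\OC^\dagger\cong\cH\otimes\OC^\dagger$, compatibly with Higgs fields.
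\item For corresponding objects, there is a natural quasi-isomorphism $\rR\nu_*\cL\simeq\HIG(\cH,\theta)$.
\item Let $f:X'\to X$ be any morphism of smooth rigid spaces, and let $\cE'^+$ be an integral Faltings' extension on $X'$ with lattice $\Lambda'$. Suppose that $df$ maps $f^*\Lambda$ to $\Lambda'$. Then a morphism of extensions $f^*\cE^+\to\cE'^+$ over $df$ induces $f^*\cL(\cH,\theta)\cong\cL(f^*\cH,f^*\theta)$.
\end{enumerate}
\end{thm}

We first work with a partial lattice $\Lambda$ and a Faltings torsor $\cP$ under $\hL^\vee$. Let $\cV$ be a generalised representation, and let $\theta$ be any $\Lambda$-small Higgs field on it. Define $\Tw(\cV,\theta)$ as the quotient of $\cP\times\cV$ by the relations
\[
[\sigma+v,m]=[\sigma,\exp(-\theta(v))m],\qquad v\in\hL^\vee .
\]
Each local section $\sigma$ of $\cP$ identifies $\Tw(\cV,\theta)$ with $\cV$. Hence $\Tw(\cV,\theta)$ is a generalised representation, and it inherits the Higgs field $\theta$. The construction is exact and compatible with tensor products. The map $[\sigma,[\sigma,m]]\mapsto m$ is independent of $\sigma$, and gives
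\begin{equation}\label{eq-inverse}
\Tw(\Tw(\cV,\theta),-\theta)\cong\cV .
\end{equation}

\begin{prop}\label{prop-twist}
The functor $S_{\cP}:(\cH,\theta)\mapsto\Tw(\nu^*\cH,\theta)$ is an equivalence of exact tensor categories from $\Lambda$-small Higgs bundles to $\Lambda$-small generalised representations. The Sen field of $S_{\cP}(\cH,\theta)$ is $\theta$.
\end{prop}
\begin{proof}
Let $(\cV,\theta)$ be either $(\nu^*\cH,\theta)$, or $(\cL,-\theta_{\cL})$ for a $\Lambda$-small $\cL$. By Theorem \ref{thm-Sen} (3) and Lemma \ref{lem-adapted}, $X$ is covered by adapted charts on which $\cV(U_\infty)=M\otimes_RR_\infty$, with $M$ stable under $\Gamma$ and $\theta$. For $\sigma$ as in \eqref{eq-adapted} and $m\in M$, we have
\[
\gamma_i[\sigma,m]=[\sigma+\partial_i,\gamma_im]=[\sigma,\exp(-\theta(\partial_i))\gamma_im].
\]
Applying Theorem \ref{thm-Sen} (3) to the module $[\sigma,M]$, we see that the Sen field of $\Tw(\cV,\theta)$ is $\theta_{\cV}+\theta$.

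In the first case this is $\theta$. In the second case it is $0$. So $\Tw(\cL,-\theta_{\cL})=\nu^*\cH$ for a vector bundle $\cH$, and $\theta_{\cL}$ descends to $\cH$ because $\nu^*$ is fully faithful. By \eqref{eq-inverse}, this defines a quasi-inverse of $S_{\cP}$. It is exact, since $\nu^*$ reflects exactness of sequences of vector bundles.
\end{proof}

\subsection{Proof of Theorem \ref{thm-corr}}
Let $(\cH,\theta)$ be $\Lambda$-small. Locally choose $\lambda_j$, $\sigma$ and $Y_j$ as before, and write $\theta=\sum_j\theta_j\otimes\lambda_j$. Locally there is $r\in\m$ such that the $\theta_j/\pi r^2$ are power-bounded. So $\exp(-\sum_j\theta_jY_j)$ is an automorphism of $\cH\otimes\OC^\dagger$. It intertwines $1\otimes\Theta$ with $\theta\otimes1+1\otimes\Theta$. The formula
\[
[\sigma,m]\mapsto\exp\big(-\textstyle\sum_j\theta_jY_j\big)m
\]
does not depend on the choices. It therefore gives an isomorphism
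\[
(S_{\cP}(\cH,\theta)\otimes\OC^\dagger,\,1\otimes\Theta)\cong(\cH\otimes\OC^\dagger,\,\theta\otimes1+1\otimes\Theta).
\]
By Proposition \ref{prop-period}, the Higgs complex of the left side is a resolution of $S_{\cP}(\cH,\theta)$. In particular $\cL(\cH,\theta)=S_{\cP}(\cH,\theta)$. By the same proposition and the projection formula, the terms of the Higgs complex of the right side are $\nu_*$-acyclic, and $\nu_*$ of that complex is $\HIG(\cH,\theta)$. Together with Proposition \ref{prop-twist}, this proves (1)--(4).

For (5), both $f^*\cP$ and $\cP'$ map to the torsor of lifts of $df:f^*\hL\to\hL'$ to $\cE'^+$. The first map is an isomorphism. So we get a map $\cP'\to f^*\cP$, equivariant for the dual of $df$. It identifies the two twists of $\nu^*f^*\cH$. \qed

\section{A classification theorem}\label{sec-class}

\subsection{Statement and preliminaries}
Fix a lattice $\Lambda$ on $X$. For a smooth morphism $f:Y\to X$, let $\mathrm{Higgs}_\Lambda(Y)$ and $\mathrm{Rep}_\Lambda(Y)$ be the categories of $f^*\Lambda$-bounded Higgs bundles and generalised representations on $Y$. For $Y=X\times Z$, their objects are families on $X$ parametrised by $Z$. With the pull-backs along all $X$-morphisms, they form stacks for the \'etale topology on the category of spaces smooth over $X$.

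\begin{dfn}\label{dfn-Simpson}
A \emph{Simpson correspondence with bound $\Lambda$} is an equivalence $S:\mathrm{Higgs}_\Lambda\to\mathrm{Rep}_\Lambda$ of stacks of $\cO$-linear exact symmetric tensor categories, such that $S(\theta(v))=\theta_{S(\cH,\theta)}(v)$ for all $(\cH,\theta)$ and all local sections $v$ of $\Lambda^\vee$.
\end{dfn}

Put $\cT_\Lambda=\pi\m\hL^\vee$, and let $\cP$ be a Faltings torsor under $\cT_\Lambda$. The colimit of the sheaves $\cP/\eta\hL^\vee$, for $0\neq\eta\in\pi\m$, is the final sheaf. So over a qcqs space one of them has a section. This proves the following lemma.

\begin{lem}\label{lem-reduce}
If $X$ is qcqs, then $\cP$ is induced by a Faltings torsor under $\eta\hL^\vee$ for some $0\neq\eta\in\pi\m$, that is, by an integral Faltings' extension with lattice $\eta^{-1}\Lambda$.
\end{lem}

The twist by the pull-backs of $\cP$ is defined for all $\Lambda$-bounded Higgs fields. By Lemma \ref{lem-reduce} and Proposition \ref{prop-twist}, applied locally, it is a Simpson correspondence $S_{\cP}$ with bound $\Lambda$. Theorem \ref{main} (3) follows from Lemma \ref{lem-reduce} and the next result.

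\begin{thm}\label{thm-class}
For every smooth rigid space $X$ and every lattice $\Lambda$, the functor $\cP\mapsto S_{\cP}$ is an equivalence from the groupoid of Faltings torsors under $\cT_\Lambda$ to the groupoid of Simpson correspondences with bound $\Lambda$.
\end{thm}

Let $D\to X$ be the closed polydisc bundle of $\Lambda$. It is a smooth commutative group over $X$, and carries a tautological form $\tau$. If $(\lambda_j)$ is a basis of $\Lambda$, then $D=X\times\bB^d$ with coordinates $s_j$, and $\tau=\sum_js_j\lambda_j$. A line bundle $\mathcal N$ on $D_{\et}$ or $D_{\proet}$ is \emph{multiplicative} if it is equipped with an associative and commutative isomorphism
\[
\mathrm{add}^*\mathcal N\cong\mathrm{pr}_1^*\mathcal N\otimes\mathrm{pr}_2^*\mathcal N
\]
on $D\times_XD$. We have $\mathrm{add}^*\tau=\mathrm{pr}_1^*\tau+\mathrm{pr}_2^*\tau$. Hence for any Simpson correspondence $S$ with bound $\Lambda$, the object $\mathcal N(S)=S(\cO_D,\tau)$ is a multiplicative line bundle on $D_{\proet}$ with Sen field $\tau$. Here we use that a linear tensor functor preserves ranks, since a rank is the trace of an identity map.

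\subsection{The case of line bundles}

\begin{prop}\label{prop-line}
The functor $\cP\mapsto\mathcal N(S_{\cP})$ is an equivalence from Faltings torsors under $\cT_\Lambda$ to multiplicative line bundles on $D_{\proet}$ with Sen field $\tau$.
\end{prop}
\begin{proof}
Both sides are stacks on $X_{\et}$. It suffices to show that both are gerbes, and that the functor is bijective on sheaves of automorphisms.

On a chart with $\partial_i\in p^2\Lambda^\vee$, the cocycle \eqref{eq-adapted} defines a Faltings torsor. So both stacks have objects locally. Given two Faltings torsors, we can locally reduce both to the same group $\eta\hL^\vee$ by Lemma \ref{lem-reduce}. Applying Lemma \ref{lem-adapted} twice, we find charts adapted to both. On such a chart they have the same cocycle, so they are isomorphic.

If $\mathcal N$ and $\mathcal N'$ are multiplicative with Sen field $\tau$, then $\mathcal N'\otimes\mathcal N^{-1}$ has Sen field $0$. By Theorem \ref{thm-Sen}, it comes from a multiplicative line bundle on $D_{\et}$. By Proposition \ref{prop-ext} (2), this is trivial \'etale locally on $X$. Thus both stacks are gerbes.

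The automorphism sheaf of $\cP$ is $\nu_*\cT_\Lambda=\pi\m\Lambda^\vee$. That of $\mathcal N(S_{\cP})$ is the sheaf of homomorphisms $D\to\mathbb G_m$. The map between them is $v\mapsto\exp(-\tau(v))$. It is bijective by Proposition \ref{prop-ext} (1).
\end{proof}

\subsection{The case of higher rank}

\begin{prop}\label{prop-higher}
Let $S$ and $S'$ be Simpson correspondences with bound $\Lambda$. Every isomorphism $\mathcal N(S)\cong\mathcal N(S')$ of multiplicative line bundles comes from a unique isomorphism $S\cong S'$.
\end{prop}
\begin{proof}
Put $\Phi=S'^{-1}\circ S$. We are given a multiplicative isomorphism $\phi:\Phi(\cO_D,\tau)\to(\cO_D,\tau)$. Every bounded Higgs bundle of the form $(\cO_Y,\omega)$ is the pull-back of $(\cO_D,\tau)$ along a unique map $Y\to D$, so $\phi$ is defined on these too. We have to extend $\phi$ uniquely to a tensor isomorphism $\Phi\cong\mathrm{id}$. By the uniqueness assertion we may work locally on $X$, and fix a basis $(\lambda_j)$ of $\Lambda$.

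Let $P=(P_1,\dots,P_d)$ be a tuple of monic polynomials of degree $n$ over $\cO^+(Y)$. Put
\[
B_P=\cO_Y[s_1,\dots,s_d]/(P_1(s_1),\dots,P_d(s_d)),
\]
with Higgs field $\sum_js_j\lambda_j$. This is an object of $\mathrm{Higgs}_\Lambda(Y)$. It is pulled back from the universal case $Y=H_n:=X\times\bB^{nd}$. We use two facts.
\begin{enumerate}
\item[(a)] An object $(\cH,\sum_j\theta_j\lambda_j)$ of rank $n$ is \emph{killed by} the tuple $P$ of characteristic polynomials of the $\theta_j$, meaning that $P_j(\theta_j)=0$ for all $j$. If $\cH$ is killed by $P$, evaluation at $1$ identifies the sheaf of Higgs morphisms $B_P\to\cH$ with $\cH$. In particular, $\cH$ is locally a quotient of a sum of copies of $B_P$.
\item[(b)] On the dense Zariski open subset of $H_n$ where the $P_j$ are separable, $B_P$ is \'etale locally the direct sum of the objects $(\cO,\omega)$, where $\omega$ runs through the tuples of roots.
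\end{enumerate}
A map of vector bundles on a smooth space is determined by its restriction to a dense Zariski open subset. So (a) and (b) imply uniqueness.

For existence, let $q:Z_n\to H_n$ be the finite flat cover with algebra $B_P$. Eliminating the constant coefficients of the $P_j$ shows that $Z_n\cong X\times\bB^{nd}$, which is smooth over $X$. Apply $\Phi$ and then $\phi$ to the canonical surjection $q^*B_P\to(\cO_{Z_n},\sum_js_j\lambda_j)$. We obtain a surjection $q^*\Phi(B_P)\to\cO_{Z_n}$, and by adjunction a map
\[
\phi_P:\Phi(B_P)\to B_P .
\]
This map respects Higgs fields, so its image is an ideal of $B_P$. It is the unit ideal by the surjectivity just noted. The ranks agree, so $\phi_P$ is an isomorphism. We define $\phi_P$ over any $Y$ by pull-back.

By construction, $\phi_P$ and $\phi$ are compatible with the map $B_P\to(\cO,\omega)$ for each tuple of roots $\omega$. So in the situation of (b), $\phi_P$ is the direct sum of the maps $\phi$. It follows that $\phi_{PP'}$ and $\phi_P$ are compatible with the surjection $B_{PP'}\to B_P$, where the product is taken componentwise. Indeed, this can be checked on a dense Zariski open subset of $H_n\times_XH_{n'}$.

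If $\cH$ is killed by $P$, then so is $\Phi(\cH)$. We define $\phi_{\cH}$ as the composite
\[
\Phi(\cH)=\mathcal Hom(B_P,\Phi\cH)\cong\mathcal Hom(\Phi B_P,\Phi\cH)\cong\mathcal Hom(B_P,\cH)=\cH,
\]
where $\mathcal Hom$ denotes Higgs morphisms. By the previous paragraph, $\phi_{\cH}$ is independent of $P$. It respects Higgs fields, is natural in $\cH$, commutes with pull-backs, and extends $\phi$. Finally, (a) reduces the identity $\phi_{\cH\otimes\cH'}=\phi_{\cH}\otimes\phi_{\cH'}$ to the pair $B_P,B_{P'}$ over $H_n\times_XH_{n'}$. Then (b) reduces it to a pair $(\cO,\omega),(\cO,\omega')$, where it is the multiplicativity of $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-class}]
The functor $S\mapsto\mathcal N(S)$ is fully faithful by Proposition \ref{prop-higher}. Its composite with $\cP\mapsto S_{\cP}$ is an equivalence by Proposition \ref{prop-line}. Hence both functors are equivalences.
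\end{proof}

\begin{cor}\label{cor-lift}
A qcqs smooth rigid space $X$ has a Simpson correspondence with some bound if and only if it has a flat lifting to $\mathrm B_{\rm dR}^+/\xi^2$.
\end{cor}
\begin{proof}
By \cite[\S7]{Guo}, $X$ lifts if and only if $\tau_{\le1}\rR\nu_*\OX$ is the direct sum of its shifted cohomology sheaves. This means that some map $\Omega^1_X(-1)[-1]\to\rR\nu_*\OX$ induces the canonical isomorphism in degree $1$. By adjunction, it means that there is a Faltings torsor $\cQ$ under $\nu^*T_X(1)$.

A Simpson correspondence provides such a $\cQ$ by Theorem \ref{thm-class}. Conversely, let $\cQ$ be given. Since $X$ has a formal model, it has a lattice $\Lambda$ by \eqref{eq-Smith}. The argument for Lemma \ref{lem-reduce} reduces $\cQ$ to $p^{-N}\hL^\vee$ for some $N$. This group is contained in $\cT_{p^{N+2}\Lambda}$, so there is a Simpson correspondence with bound $p^{N+2}\Lambda$.
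\end{proof}

\section{The optimal bound in the good reduction case}\label{sec-opt}

\subsection{Statement and preliminaries}
Let $\fX\ne\emptyset$ be a quasi-compact smooth formal $\cO_C$-scheme of relative dimension $d\ge1$, with a lifting $\tX$ to $A_2$. Put $\Lambda=\pi\Omega^+(-1)$, and let $\cP$ be the torsor of Proposition \ref{prop-model}. Write $\cP/p^c$ for $\cP/p^c\hL^\vee$. A global section of $\cP/p^c$ is the same as a subtorsor under $p^c\hL^\vee$. One exists if and only if $p^c$ divides the class of $\cP$. Thus
\[
c(\tX)=\sup\{c\in\bQ_{\ge0}:(\cP/p^c)(X)\ne\emptyset\}.
\]
Let $\fX_1$ be the special fibre, and let $F$ be its absolute Frobenius. Let $\fX_2$ be the base change of $\tX$ along the map $A_2\to W_2(\kappa)$ induced by $\cO_C^\flat\to\kappa$. Recall that $h$ is the least $n\ge1$ such that $F^n$ lifts to an endomorphism of $\fX_2$. We fix a homomorphism $W(\kappa)\to\cO_C$ inducing the identity of $\kappa$. It lifts uniquely to $A_2$.

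\begin{thm}\label{thm-Frob}
\begin{enumerate}
\item Let $a\le\frac2{p-1}$ be rational. There is a Simpson correspondence with bound $p^a\Omega^+(-1)$ whose restriction to $\Lambda$-small objects is isomorphic to $S_{\cP}$ if and only if $a>\frac2{p-1}-c(\tX)$.
\item If $h=\infty$, then $c(\tX)=0$. If $h<\infty$, then $0<c(\tX)\le\frac1{p^{h-1}(p-1)}$.
\item If $h<\infty$ and $\tX=\fX_0\widehat\otimes_{W(\kappa)}A_2$ for a smooth formal $W(\kappa)$-scheme $\fX_0$, then $c(\tX)\ge\frac1{p^h-1}$.
\end{enumerate}
\end{thm}

Write $\cO_1$ and $\cO_2$ for the structure sheaves of $\fX_1$ and $\fX_2$. For a sheaf of $\cO_1$-algebras $\mathcal B$, a \emph{Witt lift} with values in $\mathcal B$ is a ring homomorphism $\cO_2\to W_2(\mathcal B)$ which lifts $\cO_2\to\cO_1\to\mathcal B$. It is automatically $W_2(\kappa)$-linear, since $\kappa$ is perfect.

\begin{lem}\label{lem-Witt}
For $n\ge1$, lifts of $F^n$ to $\fX_2$ correspond bijectively to Witt lifts with values in $\cO_1^{1/p^{n-1}}$.
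\end{lem}
\begin{proof}
The ring homomorphism $(a_0,a_1)\mapsto(a_0,\tilde a_0^p+p\tilde a_1)$ identifies $W_2(\cO_1)$ with
\[
\{(a,b)\in\cO_1\times\cO_2: a^p=\bar b\}.
\]
So a lift $\Phi$ of $F^n$ is the same as a homomorphism $b\mapsto(\bar b^{p^{n-1}},\Phi(b))$ from $\cO_2$ to $W_2(\cO_1)$ which lifts $F^{n-1}$. Now apply the isomorphism $F^{1-n}:\cO_1\to\cO_1^{1/p^{n-1}}$.
\end{proof}

Let $\cO^\flat$ be the tilt of $\OXp$, and let $\varpi=(p^{1/p^n})_n\in\cO_C^\flat$. We may take $\xi=p-[\varpi]$. The sheaf $\overline\cO=\OXp/\m\OXp=\cO^\flat/\m^\flat\cO^\flat$ is perfect, and $\bA_2\to W_2(\overline\cO)$ sends $\xi$ to $p$. Witt lifts with values in $\overline\cO$ form a pseudo-torsor under the derivations $\cO_1\to\overline\cO$, that is, under $\hL^\vee/\m\hL^\vee$. The map from $\cP$ to this pseudo-torsor is equivariant. Therefore
\begin{equation}\label{eq-modm}
\varinjlim_{c\to0^+}\cP/p^c=\{\text{Witt lifts with values in }\overline\cO\}.
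\end{equation}

\subsection{Proof of Theorem \ref{thm-Frob}}
(1) Put $b=\frac2{p-1}-a\geq0$, so that $p^a\Omega^+(-1)=\pi p^{-b}\Lambda$. If $b<c(\tX)$, then $\cP$ has a subtorsor under $p^c\hL^\vee$ for some $c>b$. Twisting by it gives the required extension of $S_{\cP}$.

Conversely, suppose that an extension exists. By Theorem \ref{thm-class}, it is $S_{\cP'}$ for a Faltings torsor $\cP'$ under $p^b\m\hL^\vee$. For rational $\delta>0$, apply the full faithfulness in that theorem to the bound $\pi p^\delta\Lambda$. It gives an isomorphism between the torsors under $p^{-\delta}\m\hL^\vee$ induced by $\cP$ and $\cP'$, and these isomorphisms are compatible as $\delta$ varies.

So we may view $\cP$ and $\cP'$ inside a single torsor under $\nu^*V$, where $V=\Lambda^\vee[\frac1p]$. The subtorsors $\cP$ and $\cP'+\hL^\vee$ then differ by a section of $V/\Lambda^\vee$ which is killed by $\m$. This section is zero, because $\cO_X^+(U)$ is the unit ball of the supremum norm for every affinoid $U\in X_{\et}$. Hence $\cP'\subset\cP$. By Lemma \ref{lem-reduce}, $\cP'$ has a subtorsor under $p^c\hL^\vee$ for some $c>b$. So $b<c(\tX)$.

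\medskip
(2) Suppose that $h<\infty$. Since $\overline\cO$ is perfect, Lemma \ref{lem-Witt} provides a global section of \eqref{eq-modm}. As $X$ is qcqs, it comes from $\cP/p^c$ for some $c>0$. So $c(\tX)>0$.

For the upper bounds, let $0<c<c'$ be rational, and suppose that $\cP/p^{c'}$ has a global section. Let $\psi$ be the Witt lift which it defines by \eqref{eq-modm}. Let $\Spf(A)\subset\fX$ be a nonempty open which is \'etale over the formal torus, with coordinates $T_i$ and generic fibre $U$. The associated cover $U_\infty$ is affinoid perfectoid, with integral ring $A_\infty=\widehat\bigoplus_\alpha AT^\alpha$. The subring $A_\infty/\m A_\infty$ of $\overline\cO(U_\infty)$ is the perfection of $A_1=A/\m A$. Its subring $A_1^{1/p^n}$ is spanned over $A_1$ by the $T^\alpha$ with $p^n\alpha\in\bZ^d$.

Lift the $T_i$ to $\tX$, and let $\sigma\in\cP(U_\infty)$ send these lifts to the $[T_i^\flat]$. Then $\sigma$ satisfies \eqref{eq-adapted}. By \'etaleness, the Witt lift $\psi_0$ defined by $\sigma$ has values in $A_1$. The group $\rH^1(U_\infty,\OXp)$ is killed by $\m$. So the image of our section in $(\cP/p^c)(U_\infty)$ lifts to an element
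\[
\sigma+\sum_jv_j\,\pi^{-1}\partial_j\in\cP(U_\infty),\qquad v_j=\sum_\alpha v_{j,\alpha}T^\alpha\in A_\infty .
\]
This element is $\Gamma$-invariant modulo $p^c$, which means that
\begin{equation}\label{eq-inv}
(\gamma_i-1)v_j+\delta_{ij}\pi\in p^cA_\infty\qquad\text{for all }i,j.
\end{equation}
The component $\alpha=0$ of \eqref{eq-inv} gives $c\le\frac1{p-1}$.

Suppose now that $c>\frac1{p^n(p-1)}$ for some $n\ge1$. If $p^n\alpha_i\notin\bZ$, then $\nu_p(\zeta^{\alpha_i}-1)\le\frac1{p^n(p-1)}<c$. So \eqref{eq-inv} gives $v_{j,\alpha}\in\m A$. Hence the reductions of the $v_j$ lie in $A_1^{1/p^n}$. Thus $\psi-\psi_0$ takes values of the form $p[x]=(0,x^p)$ with $x\in A_1^{1/p^n}$. Since the opens $\Spf(A)$ form a basis of $\fX$, it follows that $\psi$ is a Witt lift with values in $\cO_1^{1/p^{n-1}}$. By Lemma \ref{lem-Witt}, $h\le n$.

If $h=\infty$, this excludes every $c>0$. If $2\le h<\infty$, taking $n=h-1$ gives $c\le\frac1{p^{h-1}(p-1)}$. The bound for $h=1$ was obtained above.

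\medskip
(3) Let $c\in\bZ[\frac1p]\cap[0,1]$. We identify $\OXp/p^c$ with $\cO^\flat/\varpi^c$. The sheaf $\cP/p^c$ has the following two descriptions.
\begin{enumerate}
\item[(i)] It is the sheaf of $W(\kappa)$-algebra maps $\cO_{\fX_0}\to\bA_2/\xi[\varpi^c]$ lifting $\cO_{\fX_0}\to\OXp$.
\item[(ii)] It is the sheaf of $W(\kappa)$-algebra maps $\cO_{\fX_0}\to\bA_2/[\varpi^c]=W_2(\cO^\flat)/[\varpi^c]$ lifting $\cO_{\fX_0}\to\OXp/p^c$.
\end{enumerate}
Indeed, in both cases we lift along a square-zero extension with kernel $\xi\OXp/p^c$. So both sheaves are pseudo-torsors under $\hL^\vee/p^c$, and both receive an equivariant map from $\cP$.

Suppose that $\cP/p^c$ has a global section. We construct one of $\cP/p^{c'}$, where $c'=(1+c)/p^h\le1$. Reducing description (i) modulo $p$ gives a ring homomorphism
\[
j:\cO_1\to\cO^\flat/\varpi^{1+c}
\]
which lifts the structure map $\cO_1=\cO_{\fX_0}/p\to\OXp/p$. Taking $p^{h-1}$-th roots, we obtain
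\[
j':\cO_1^{1/p^{h-1}}\to\cO^\flat/\varpi^{pc'},
\]
whose restriction to $\cO_1$ is the reduction of $j$. In $W_2(\cO^\flat)$ we have
\[
(\varpi^{pc'}x,\varpi^{pc'}y)=[\varpi^{c'}]\cdot(\varpi^{(p-1)c'}x,y).
\]
So $W_2(\cO^\flat)/[\varpi^{c'}]$ is a quotient of $W_2(\cO^\flat/\varpi^{pc'})$. Let $\psi$ be the Witt lift attached to a lift of $F^h$, and consider the composite
\[
\cO_{\fX_0}\to\cO_2\xrightarrow{\ \psi\ }W_2(\cO_1^{1/p^{h-1}})\xrightarrow{W_2(j')}W_2(\cO^\flat/\varpi^{pc'})\to W_2(\cO^\flat)/[\varpi^{c'}].
\]
It lifts the structure map to $\OXp/p^{c'}$, and it is $W(\kappa)$-linear because $\kappa$ is perfect. By (ii), it is a global section of $\cP/p^{c'}$.

Starting from $c=0$ and iterating, we obtain global sections for $c=p^{-h}+p^{-2h}+\dots+p^{-mh}$ and every $m$. These numbers tend to $\frac1{p^h-1}$. \qed

\begin{rmk}
By induction on $m$, the sections constructed in (3) are compatible. So they define a single equivalence on all objects which are $p^a\Omega^+(-1)$-bounded for some $a>\frac2{p-1}-\frac1{p^h-1}$. Theorem \ref{thm-corr} applies to each of the subtorsors, so this equivalence also compares cohomology.
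\end{rmk}

\begin{exam}
If $\fX_1$ is a proper curve of genus at least two, then $h=\infty$. Suppose otherwise, and write a lift of $F^h$ as $\Phi(b)=b^{p^h}+p\delta(b)$. The map
\[
p^{-1}d\Phi:F^{h*}\Omega^1_{\fX_1}\to\Omega^1_{\fX_1},\qquad d\bar b\mapsto p^{h-1}\bar b^{p^h-1}d\bar b+d\delta(b),
\]
vanishes for degree reasons. For $h=1$ this is impossible, since $\bar b^{p-1}d\bar b$ is not exact when $\bar b$ is a local coordinate. For $h\ge2$ it shows that every $\delta(b)$ is a $p$-th power. The Witt lift $b\mapsto(\bar b,\delta(b)^{1/p^{h-1}})$ then has values in $\cO_1^{1/p^{h-2}}$. This contradicts the minimality of $h$.
\end{exam}

\begin{exam}
If $\fX_1$ is an abelian variety of dimension $g$ and $p$-rank zero, then $h\le g+1$. By Lemma \ref{lem-Witt}, the obstruction to lifting $F^n$ lies in $\rH^1(\fX_1,T_{\fX_1}\otimes\cO_1^{1/p^n})$, and it is the image of the obstruction for $n=1$. It vanishes for $n=g+1$, because $T_{\fX_1}$ is trivial and $F^g$ is zero on $\rH^1(\fX_1,\cO_1)$.
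\end{exam}

\subsection{An obstruction in rank one}
Put $W=W(\kappa)$, and let $G=\za g\ya$ be cyclic of order $p$. The Godeaux--Serre construction (\cite{Ser}, \cite[\S4.2]{Ray}) gives a smooth projective complete intersection $Y$ of relative dimension two over $W$ on which $G$ acts freely. In particular $Y_C$ is connected and $\rH^1(Y_C,\cO)=0$.

Let $Q(z)=1+z+\dots+z^{p-1}$ and $N=W[z]/(Q)$, with $g$ acting by multiplication by $z$. We view $N$ and its dual $N^\vee$ as affine spaces over $W$, with dual coordinates $x_i$ and $y_i$. Let $\fX_0$ be the $p$-adic completion of
\[
(N\times N^\vee\times Y)/G .
\]
It is smooth over $W$ of relative dimension $2p$. The $G$-invariant form $\sum_iy_i\,dx_i$ descends to a form $\omega$ on $\fX_0$. Let $X$ be the generic fibre of $\fX_0\widehat\otimes_W\cO_C$.

\begin{thm}\label{thm-sharp}
Let $\lambda\in C$. There is a generalised representation of rank one on $X$ with Sen field $\lambda\omega/t$ if and only if $\nu_p(\lambda)>\frac2{p-1}$.
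\end{thm}
\begin{proof}
If $\nu_p(\lambda)>\frac2{p-1}$, apply Proposition \ref{prop-model} and Theorem \ref{thm-corr} to $(\cO_X,\lambda\omega/t)$. Suppose now that $\nu_p(\lambda)\le\frac2{p-1}$, and that $\cL$ has rank one and Sen field $\lambda\omega/t$. Put $\mu=\zeta_p\pi^2/\lambda\in\cO_C$.

\emph{Step 1: a test space.} Let $v=Q(z)/(z-\zeta_p)\in N\otimes\cO_C$, and let $\ell\in N^\vee\otimes\cO_C$ be evaluation at $z=\zeta_p$. Then
\[
gv=\zeta_pv,\qquad g\ell=\zeta_p^{-1}\ell,\qquad\ell(v)=Q'(\zeta_p)=\frac p{\zeta_p\pi}.
\]
Put $B=C\za T^{\pm1},s\ya$ and $U=\Spa(B,B^\circ)$, with $g(T,s)=(\zeta_pT,s)$. The map $(T,s)\mapsto(Tv,\mu sT^{-1}\ell)$ is integral and $G$-equivariant. It induces a $G$-invariant map
\[
Z:=U\times Y_C\to X,
\]
under which $\lambda\omega$ pulls back to $\lambda\mu\ell(v)s\dlog T=p\pi s\dlog T$. So the pull-back $\cL_Z$ is $G$-equivariant, with Sen field $p\pi s\dlog T/t$.

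\emph{Step 2: a norm equation.} Let $Z_\infty\to Z$ be obtained by adjoining all $T^{1/p^n}$. Lift $g$ to the automorphism $\gamma$ of $Z_\infty$ with $\gamma T^{1/p^n}=\zeta_{p^{n+1}}T^{1/p^n}$. Then $\gamma^p$ is the standard generator of the Galois group of $Z_\infty\to Z$. Let $\cL_1$ be the generalised representation on $Z$ which has a basis $e$ over $Z_\infty$ with
\[
\gamma^pe=\exp(-p\pi s)e .
\]
It is pulled back from $U$. By Theorem \ref{thm-Sen} (3), its Sen field is $p\pi s\dlog T/t$. Hence $\cL_Z\cong\nu^*\mathcal M\otimes\cL_1$ for a line bundle $\mathcal M$ on $Z$.

The sections $m\otimes e$, with $m\in\mathcal M$, are exactly the sections of $\cL_Z$ over $Z_\infty$ on which $\gamma^p$ acts by $\exp(-p\pi s)$. This holds over every open subset of $Z$. Since $\gamma$ fixes $s$, it preserves these sections. So it defines a $g$-semilinear automorphism $\beta$ of $\mathcal M$ with $\beta^p=\exp(-p\pi s)$.

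The Picard scheme of $Y_C$ is discrete, and $\operatorname{Pic}(B)=\operatorname{Pic}(\kappa[T^{\pm1},s])=0$ by \cite{HP}. By GAGA over $B$, the bundle $\mathcal M$ is therefore pulled back from a line bundle $\mathcal M_0$ on $Y_C$. Since $g^*\mathcal M\cong\mathcal M$, there is a $g$-semilinear automorphism $\beta_0$ of $\mathcal M_0$. Then $\beta_0^p\in C^\times$, and $\beta=u\beta_0$ for some $u\in\cO(Z)^\times=B^\times$. Consequently
\begin{equation}\label{eq-norm}
\prod_{i=0}^{p-1}u(\zeta_p^iT,s)\in C^\times\cdot\exp(-p\pi s).
\end{equation}

\emph{Step 3: the equation has no solution.} Up to a constant, $u=T^mu'$ with $\|u'-1\|<1$. Equation \eqref{eq-norm} forces $m=0$. So we may assume that $\|u-1\|<1$. Write $B=B_-\oplus C\za s\ya\oplus B_+$ according to the sign of the exponent of $T$, and $u-1=w_-+w_0+w_+$ accordingly. Dividing $u$ by $(1+w_-)(1+w_0)(1+w_+)$ gives an element at distance at most $\|u-1\|^2$ from $1$. Iterating, we obtain
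\[
u=u_-u_0u_+,\qquad u_\pm\in1+B_\pm,\quad u_0\in C\za s\ya,
\]
with all three factors at distance less than $1$ from $1$. In particular $\log u_\pm\in B_\pm$.

Take logarithms in \eqref{eq-norm} and compare the coefficients of $T^0$. We find that $p\log u_0+p\pi s$ is constant. So $u_0$ is a nonzero multiple of the power series $\exp(-\pi s)$. But this series is not in $C\za s\ya$, since $|\pi^k/k!|=|\pi|$ whenever $k$ is a power of $p$. This is a contradiction.
\end{proof}

\section{Appendix}
We prove the result on polydiscs used in Proposition \ref{prop-line}. Affinoid algebras carry the supremum norm, and rings of power series the Gauss norm. For a power series $f(s)$, put $\delta f=f(s+s')-f(s)-f(s')$. We use twice the following fact: for real $r\geq0$,
\begin{equation}\label{eq-radius}
r^k/|k!|\to0\quad\Longleftrightarrow\quad r<|\pi| .
\end{equation}
The quotient of Artin--Hasse series in the next proof is a classical device in the theory of $p$-adic differential equations of rank one, going back to Dwork, Robba and Matsuda; see \cite{Pul}.

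\begin{lem}\label{lem-field}
Let $K$ be a complete algebraically closed extension of $C$. Let $f\in sK[s]$ be such that the formal series $\exp(\delta f)$ is a unit of $K\za s,s'\ya$. Then $f=as+\log u$ for some $a\in K$ and some $u\in1+sK\za s\ya$ with $\|u-1\|<1$.
\end{lem}
\begin{proof}
We use induction on the degree $n$ of $f$. The case $n\le1$ is trivial. Let $n\ge2$, let $a_n$ be the leading coefficient, and put $z=\exp(\delta f)$. Then $\partial_s^kz=P_kz$, where $P_k$ is a polynomial whose homogeneous part of highest degree is
\[
(na_n)^k\big((s+s')^{n-1}-s^{n-1}\big)^k .
\]
So $\|P_k\|\ge|na_n|^k$. Since the coefficients of $z$ tend to zero, $\|\partial_s^kz/k!\|\to0$. As $z$ is a unit, also $\|P_k/k!\|\to0$. By \eqref{eq-radius}, $|na_n|<|\pi|$.

Write $n=n'p^m$ with $p\nmid n'$. Choose $b\in K$ with $b^{p^m}=p^ma_n/\pi$. Then $|b|<1$. Let $E(y)=\exp(\sum_jy^{p^j}/p^j)\in\bZ_p[[y]]$ be the Artin--Hasse series, and put $y=bs^{n'}$. The series $u_1=E(\zeta_{p^{m+1}}y)/E(y)$ lies in $1+sK\za s\ya$ and satisfies $\|u_1-1\|<1$. Its logarithm
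\[
\log u_1=\sum_{j=0}^m\big(\zeta_{p^{m+1}}^{p^j}-1\big)\frac{y^{p^j}}{p^j}
\]
is a polynomial with leading term $a_ns^n$. The induction hypothesis applies to $f-\log u_1$.
\end{proof}

\begin{prop}\label{prop-ext}
Let $U=\Spa(R,R^\circ)$ be a reduced affinoid rigid space over $C$.
\begin{enumerate}
\item The homomorphisms $U\times\bB^d\to\mathbb G_m$ over $U$ are exactly the series $\exp(\sum_jv_js_j)$ with $v_j\in\pi\m R^\circ$.
\item Every multiplicative line bundle $\mathcal M$ on $(U\times\bB^d)_{\et}$ becomes trivial, as a multiplicative line bundle, over an \'etale covering of $U$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) As a formal series, a homomorphism has the form $\exp(\sum_jv_js_j)$ with $v_j\in R$. The supremum norm is power-multiplicative and defines the topology of $R$. By \eqref{eq-radius}, the series converges if and only if $\|v_j\|<|\pi|$ for all $j$.

(2) A multiplicative line bundle is a commutative extension of $U\times\bB^d$ by $\mathbb G_m$. It splits if it splits over each factor of $\bB^d$. So we may assume that $d=1$. By compactness, it suffices to work near a point $x$ of the Berkovich spectrum of $R$. Let $\mathscr H(x)$ be its completed residue field.

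The ring $\mathscr H(x)\za s\ya$ is a principal ideal domain, so $\mathcal M$ has a generator on the fibre over $x$. A sufficiently close approximation of it is still a generator, and is defined over an affinoid neighbourhood of $x$. The image of its zero locus is compact and misses $x$. After shrinking $U$, we may therefore assume that $\mathcal M$ has a generator.

The multiplicative structure is now given by a symmetric $2$-cocycle $z\in R\za s,s'\ya^\times$. Rescaling the generator, we arrange that $z(s,0)=z(0,s')=1$. A unit with constant term $1$ satisfies $\|z-1\|<1$, by the maximum principle. So $\log z\in R\za s,s'\ya$ is a symmetric additive cocycle. By Lazard's lemma \cite[Lemme 3]{Laz}, its homogeneous part of degree $n\geq2$ is $a_n\delta(s^n)$ with $a_n\in R$. Since $\|\delta(s^n)\|\ge|p|$, the $a_n$ tend to zero. Thus $\log z=\delta f$ with $f\in s^2R\za s\ya$. Changing the generator by the exponential of a tail of $f$, we may assume that $f$ is a polynomial.

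Let $K$ be the completed algebraic closure of $\mathscr H(x)$. By Lemma \ref{lem-field}, we have $f=as+\log u$ over $K$. Each finite extension of $\mathscr H(x)$ is the fibre of a finite \'etale cover $\Spa(R',R'^\circ)$ of an affinoid neighbourhood of $x$ \cite[Theorem 3.4.1]{Ber}. The images of these rings $R'$ have dense union in $K$. So we can choose such an $R'$, and approximations $a'\in R'$ and $u'\in1+sR'[s]$ of $a$ and $u$, such that
\[
\|u'-1\|<1,\qquad\|f-a's-\log u'\|<|\pi|
\]
at the unique point over $x$. After shrinking the neighbourhood, first the former and then the latter inequality holds over all of $R'$. Then
\[
w=u'\exp(f-a's-\log u')
\]
is a unit of $R'\za s\ya$ with $\log w=f-a's$. Hence $w(s+s')w(s)^{-1}w(s')^{-1}=z$, and the cocycle is trivial over $R'$.
\end{proof}

\end{document}
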